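\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Nik}{\mathcal N}
\newcommand{\DD}{\mathsf D}
\newcommand{\st}{{\rm st}}
\newcommand{\os}{{\rm os}}
\newcommand{\mx}{{\rm mx}}
\newcommand{\out}{{\rm out}}

\begin{document}

\title[Total loss of smoothness for the Euler equations]
{Total loss of smoothness for the Euler equations just below the Lipschitz class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bardos and Titi showed that a solution of the three-dimensional Euler
equations can pass instantly from $C^{0,\alpha}$ to $C^{0,\alpha^2}$. We show
that all regularity can be lost, and that the loss can be forced by the data.
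For every modulus of continuity weaker than the Lipschitz one, we construct a
periodic initial velocity with that modulus which has exactly one admissible
weak solution. This solution conserves energy, and at no time $t\neq0$ does it
belong to a H\"older, Sobolev or Besov space of positive order. The solution
is independent of one coordinate, and for such flows the condition on the
modulus is sharp. In two dimensions the same construction gives a vorticity
which starts in every supercritical Sobolev space and instantly loses all
fractional regularity. It also gives bounded vorticities whose Sobolev
exponent decays at the fastest possible rate, $1/t$.
\end{abstract}
\maketitle

{\bf MSC Classification}: 35Q31, 76B03.

{\bf Keywords}: Euler equations, loss of smoothness, admissible weak solutions,
mixing, conservation of energy.

\section{Introduction}

The Cauchy problem for the Euler equations of an ideal incompressible fluid,
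\begin{equation}\label{euler}
\partial_tu+\nabla\cdot(u\otimes u)=-\nabla p,\qquad \nabla\cdot u=0,
\end{equation}
is well posed for a short time when the initial velocity is a little smoother
than Lipschitz. Below that level two questions arise. How much regularity can
disappear at once? And is the loss imposed by the data, or is it a feature of
one weak solution among many?

Bardos and Titi \cite{BT} approached the first question through the shear flow
$(u_1(x_2),0,u_3(x_1-tu_1(x_2)))$ of DiPerna and Majda \cite{DM}. A shear flow
always retains some H\"older regularity. We therefore work in the larger class
of all flows on $\T^3=(\R/\mathbb Z)^3$ that do not depend on $x_3$. Such a
flow $u=(v,u_3)$ consists of a planar Euler flow and a transported third
component:
\begin{equation}\label{planar}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\Delta^{-1}\omega,
\qquad \partial_tu_3+v\cdot\nabla u_3=0 .
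\end{equation}
Here $\nabla^\perp=(-\partial_2,\partial_1)$. Smooth solutions of
\eqref{planar} exist for all time \cite{MB}. We also consider the planar
equations on their own, on $\T^2$ or $\R^2$.

For the second question we use the customary class of weak solutions.

\begin{definition}
Let $I$ be an interval containing $0$. A weakly continuous map $u:I\to L^2$ is
an admissible solution with data $u_0$ if it solves \eqref{euler} in the sense
of distributions, $u(0)=u_0$, and $\|u(t)\|_2\le\|u_0\|_2$ for all $t\in I$.
\end{definition}

No symmetry is required of an admissible solution. The only property of this
class that we need is the weak--strong stability estimate; see
\cite[Section 4.4]{Lions} and \cite{DS}.

\begin{lemma}\label{weakstrong}
Let $u$ be an admissible solution, and let $U$ be a solution which is
continuous in time with values in every $H^k$. Then
\[
\|u(t)-U(t)\|_2\le\|u_0-U(0)\|_2\,\exp\Big|\int_0^t\|\nabla U\|_\infty\,dt'\Big| .
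\]
\end{lemma}

Section~\ref{S2} states the results and reduces them to one proposition about
smooth planar flows. That proposition is proved in
Sections~\ref{S3}--\ref{S5}. Section~\ref{S6} concerns the energy.

\section{The Cauchy problem and total loss of smoothness}\label{S2}

We first recall what is known.
\begin{enumerate}
\item The equations are locally well posed in $C^{1,\alpha}$ \cite{MB} and in
$W^{\sigma,p}$ for $\sigma>1+d/p$, $1<p<\infty$ \cite{KP}. They are ill posed
in $C^1$ \cite{BL,EM}. Finite-time blow-up from smooth data in three
dimensions has recently been announced; see \cite{ABC} and the references
there.

\item On $\R^3$, Luo \cite{Luo} proved norm inflation in $H^\sigma$ for
$0<\sigma<5/2$. Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO} constructed
solutions whose Sobolev exponent decreases continuously in time.

\item In the plane, bounded vorticity gives a unique solution \cite{Y}, whose
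regularity may deteriorate gradually \cite{BC,Je}. Bru\`e and Nguyen \cite{BN}
proved that if $\omega_0\in L^\infty\cap H^\sigma(\T^2)$ and $0<\sigma<1$, then
$\omega(t)\in H^{\sigma/(1+Ct)}$. C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski
\cite{CMO} found unbounded $\omega_0\in H^\sigma(\R^2)$ for which $\omega(t)$
instantly leaves $H^s$ for all $s>\sigma(2-\sigma)/(2-\sigma^2)$.

\item Elgindi and Huang \cite{EH} constructed steady planar flows, with
algebraically singular vorticity, in which particles reach a stagnation point
in finite time. A third component carried by such a flow can become
discontinuous. This is the nearest precedent we know for the H\"older part of
our theorem. Their result does not concern uniqueness or the Sobolev
regularity of transported quantities.

\item For the linear transport equation, with a velocity designed at will,
total loss of Sobolev regularity was proved by Alberti, Crippa and Mazzucato
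\cite{ACM}; see also \cite{BN,CEIM}. Those velocities are not solutions of the
unforced Euler equations.
\end{enumerate}

The statement that we improve is the following.

\begin{theorem}[Bardos--Titi \cite{BT}]
Let $0<\alpha<1$. A shear flow with $C^{0,\alpha}$ profiles stays in
$C^{0,\alpha^2}$. For suitable such profiles it lies in no $C^{0,\beta}$ with
$\beta>\alpha^2$ when $t\ne0$.
\end{theorem}

We measure regularity in a very weak sense. For a function $f$ of $(x_1,x_2)$
and $s>0$, write $f\in\Nik^s$ if, for some $\rho>0$,
\[
\int_{|x|<\rho}|f(x+h)-f(x)|\,dx=O(|h|^s)\qquad\text{as }h\to0 .
\]
For $0<s<1$ and $1\le p,q\le\infty$, this class contains every function that
belongs to $C^{0,s}$, $W^{s,p}$ or $B^s_{p,q}$ near the origin. Given a modulus
of continuity $\mu$, put
$\|f\|_{C^\mu}=\|f\|_\infty+\sup|f(x)-f(x')|/\mu(|x-x'|)$. We assume that
\begin{equation}\label{mu}
\mu(r)/r\to\infty\qquad\text{as }r\to0 .
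\end{equation}
For concave $\mu$ this says exactly that $C^\mu$ is larger than the Lipschitz
class.

\begin{theorem}\label{main}
Let $\mu$ satisfy \eqref{mu} and let $\varepsilon>0$. There is a
divergence-free field $u_0$ on $\T^3$, independent of $x_3$, with
\[
\|u_0\|_{C^\mu}\le\varepsilon,\qquad
u_0\in W^{\sigma,p}\quad\text{whenever }1\le p<\infty,\ \sigma<1+2/p,
\]
and with the following properties.

(i) There is a global admissible solution $u$ with data $u_0$. Its energy is
constant, and every admissible solution with data $u_0$ coincides with it.

(ii) For every $t\neq0$ and every $s>0$, $u_3(t)\notin\Nik^s$.

On the other hand, every Lipschitz divergence-free field independent of $x_3$
has a global admissible solution which is H\"older continuous at each time.
\end{theorem}

Thus a single $u_0$ lies in $C^{0,\alpha}$ for all $\alpha<1$ and in $H^\sigma$
for all $\sigma<2$, while no admissible solution with these data lies in any
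$C^{0,\beta}$ or $H^s$, $\beta,s>0$, at any time $t\ne0$.

\begin{theorem}\label{plane}
Consider the Euler equations on $\T^2$ or $\R^2$.

(i) Let $\mu$ satisfy \eqref{mu}. There is $v_0\in C^\mu\cap L^2$ whose
vorticity has compact support and lies in $W^{\sigma,p}$ whenever
$1\le p<\infty$ and $\sigma<2/p$, with the following property. The admissible
solution with data $v_0$ exists globally and is unique, and
$\omega(t)\notin\Nik^s$ for every $t\ne0$ and every $s>0$.

(ii) Let $0<\sigma<1$. There are a compactly supported
$\omega_0\in L^\infty\cap H^\sigma$ and a constant $C$ such that the Yudovich
solution satisfies $\omega(t)\notin\Nik^s$ whenever $|t|\ge1$ and $s>C/|t|$.
\end{theorem}

Part (i) widens the gap of \cite{CMO} to the whole supercritical range. Part
(ii) shows that Euler flows attain the rate of \cite{BN}.

Both theorems follow from the next statement, on $\T^2$ or $\R^2$. From now on
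\emph{odd} means odd in each of $x_1$ and $x_2$; this property of the vorticity
is preserved by \eqref{planar}. We write $B_r=\{|x|<r\}$.

\begin{proposition}\label{step}
Let $\omega_0^\flat$ be smooth, odd, compactly supported, and zero near the
origin. Let $\tau>0$ and $P\ge1$, let $N$ be an odd positive integer, and let
$T\ge\max(1,N\tau)$. For every large $\lambda$, with $R=\lambda^{-P}$, there is
an odd $\omega_0^\sharp\in C_c^\infty(B_{3R}\setminus\{0\})$, with velocity
$v_0^\sharp$, such that the following hold.

(a) With $C_*$ absolute and $C,C_j$ independent of $\lambda$,
\[
\|\omega_0^\sharp\|_\infty\le C_*(1+\tau^{-1}),\qquad
\|\nabla v_0^\sharp\|_\infty\le C,\qquad
\|\nabla^j\omega_0^\sharp\|_\infty\le C_j(\lambda^{600}/R)^j .
\]

(b) Let $(\omega,u_3)$ solve \eqref{planar} with data
$(\omega_0^\flat+\omega_0^\sharp,\ \sin2\pi x_1)$. For each $t\in[N\tau,T]$
there is $h$ with $0<|h|\le\lambda^{-N}$ such that
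\begin{equation}\label{lower}
\int_{B_R}|f(x+h,t)-f(x,t)|\,dx\ge\lambda^{-3P-1600}
\qquad\text{for }f=u_3\text{ and }f=\omega .
\end{equation}
\end{proposition}

The point is that the exponent in \eqref{lower} does not depend on $N$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{plane}]
By (a), $\|v_0^\sharp\|_\infty\le CR$, and the $L^2$ norms of $v^\sharp_0$ and
$\omega_0^\sharp$ tend to $0$ as $\lambda\to\infty$. By (a) and interpolation,
\begin{equation}\label{small}
\|v_0^\sharp\|_{C^\mu}\le CR+C\sup_{r\le R}\frac r{\mu(r)},\qquad
\|\omega_0^\sharp\|_{W^{\sigma,p}}\le C\lambda^{600\sigma-P(2/p-\sigma)} .
\end{equation}

Start from $\omega_0^0=0$. Obtain $\omega_0^n$ by adding to $\omega_0^{n-1}$ the
perturbation of Proposition~\ref{step} with
\[
P=T=n,\qquad N=2n^2+1,\qquad \tau=1/(nN),\qquad \lambda=\lambda_n .
\]
For odd $n$ we conjugate this step by the symmetry
$(\omega,u_3)(x,t)\mapsto(-\omega,u_3)(x,-t)$. Then \eqref{lower} holds for
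$1/n\le(-1)^nt\le n$. Let $U^n=(v^n,u_3^n)$ be the smooth solution with data
$(v_0^n,\varepsilon_1\sin2\pi x_1)$, where $\varepsilon_1\in(0,1)$ is small and
fixed. On $\R^2$ we omit the third component.

By \eqref{small}, rapid growth of $\lambda_n$ makes the perturbations summable
in $C^\mu$, with arbitrarily small sum. It also makes their vorticities
summable in $W^{\sigma,p}$ for all rational $\sigma,p$ with $\sigma p<2$, since
for each such pair the exponent in \eqref{small} is eventually negative. The
limit $u_0$ therefore has the stated regularity.

For $m>n$ and $|t|\le n$, Lemma~\ref{weakstrong} and the $L^2$ estimate for the
equation satisfied by $\omega^m-\omega^n$ give
\[
\|U^m(t)-U^n(t)\|_2+\|\omega^m(t)-\omega^n(t)\|_2
\le G_n\big(\|v_0^m-v_0^n\|_2+\|\omega_0^m-\omega_0^n\|_2\big).
\]
Here $G_n$ depends only on the $n$th solution, and we take
$G_n\ge\exp\int_{-n}^n\|\nabla U^n\|_\infty dt$. Put
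$\delta_n=\varepsilon_1\lambda_n^{-3n-1600}$. Choose each $\lambda_m$ so large
that the right-hand side is at most $\delta_n/4$ for all $n<m$. This can be done
inductively, with finitely many conditions at each step.

Then $U^n$ and $\omega^n$ converge in $L^2$, locally uniformly in time. The
limit $u$ is a weak solution with constant energy. By
Lemma~\ref{weakstrong}, any admissible solution with data $u_0$ is within
$\delta_n/4$ of $U^n$ for $|t|\le n$. Hence it equals $u$.

Fix $t\ne0$. For all large $n$ of the right parity there is $h_n$, with
$0<|h_n|\le\lambda_n^{-2n^2}$, for which the integral in \eqref{lower} for the
limit solution is at least $\delta_n/2$. Since $\delta_n|h_n|^{-s}\to\infty$ for
every $s>0$, this proves Theorem~\ref{main}(i),(ii) and
Theorem~\ref{plane}(i).

For Theorem~\ref{plane}(ii) take $\tau=1$, $T=N+2$, and a fixed $P$ with
$P(1-\sigma)>600\sigma$. Let every odd $N$ occur infinitely often with each
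direction of time. Repeat the construction, with
$\delta_n=\lambda_n^{-3P-1600}$ and with $G_n$ chosen for $|t|\le n+T$. The
perturbations have disjoint supports, so $\omega_0$ is bounded by (a), and the
limit is the Yudovich solution. If $N\le|t|\le N+2$, then
$\omega(t)\notin\Nik^s$ for $s>(3P+1600)/N$, and $N\ge|t|/3$.

Finally, Lipschitz data have bounded planar vorticity. The Yudovich velocity is
then log-Lipschitz and conserves energy, and its flow maps preserve area and
are H\"older continuous \cite{Y,MB}. Transporting $u_3$ gives the last
assertion of Theorem~\ref{main}.
\end{proof}

\begin{remark}
Several ingredients are borrowed. The logarithmically large strain of an odd
vorticity comes from Bahouri and Chemin \cite{BC}, and Lemma~\ref{BS}(iii)
below is a form of the key lemma of Kiselev and \v Sver\'ak \cite{KS}; see
also \cite{Z}. The cancellation of strain by four-fold symmetry is due to
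Elgindi and Jeong \cite{EJ}. Alternating sine shears are Pierrehumbert's model
of mixing \cite{Pi}, and sine shears were used for loss of regularity in
\cite{CEIM}. Summing localized perturbations is standard \cite{BL,CMO}, and
uniqueness through fast approximation by smooth solutions is the argument of
\cite{Lions,Ga}. What we add is a way to make an unforced Euler flow with
Lipschitz data perform many strong alternating shears.
\end{remark}

\section{A large strain from Lipschitz data}\label{S3}

We now begin the proof of Proposition~\ref{step}. Put $L=\log\lambda$. The
perturbation has three nested parts,
\[
\omega^\sharp=\omega^\st+\omega^\os+\omega^\mx ,
\]
each transported by the full velocity. The \emph{starter} $\omega^\st$ creates a
strain of order $L$ at the origin. The \emph{oscillator} $\omega^\os$ uses it to
produce a strain that changes sign repeatedly. The \emph{mixer} $\omega^\mx$
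turns this oscillation into $N$ shears of strength about $\lambda$.

Constants $C,c>0$ are independent of $\lambda$, which is always large. We
define odd functions by their values in the first quadrant. Fix a smooth
nondecreasing $\zeta$, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$, and put $\chi=1-\zeta$. Let $K(x)=x^\perp/(2\pi|x|^2)$ and
$\DD={\rm diag}(1,-1)$. In polar coordinates, set
\[
S_f(r)=\frac2\pi\int_r^\infty\int_0^{\pi/2}f(r',\vartheta)\sin2\vartheta\,
d\vartheta\,\frac{dr'}{r'} .
\]

\begin{lemma}\label{BS}
Let $f$ be bounded, odd and supported in $B_\rho$, and let $w=K*f$. The
following hold with an absolute constant $C_0\ge1$.

(i) $w_j=0$ on $\{x_j=0\}$, $|w|\le C_0\rho\|f\|_\infty$, and
\begin{gather*}
|w(x)-w(x')|\le C_0\|f\|_\infty|x-x'|\log(e+\rho/|x-x'|),\\
\|\nabla w\|_\infty\le C_0\|f\|_\infty
\log(e+\rho\|\nabla f\|_\infty/\|f\|_\infty).
\end{gather*}

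(ii) If $f=0$ on $B_r$, then $\nabla w(0)=S_f(0)\DD$ and
$|\nabla^2w|\le C_0\|f\|_\infty/r$ on $B_{r/2}$.

(iii) $|w(x)-S_f(|x|)\DD x|\le C_0\|f\|_\infty|x|$.

(iv) Suppose that $f$ is Lipschitz and $|f|\le\Lambda$. Suppose also that for
each $x\ne0$ there is a unit vector $\nu$ with
$|\partial_\nu f|\le\Lambda/|x|$ on the disc of centre $x$ and radius $|x|/10$.
Then
\[
|\nabla w(x)-S_f(|x|)\DD|+\Big|\frac{w_1}{x_1}-S_f(|x|)\Big|
+\Big|\frac{w_2}{x_2}+S_f(|x|)\Big|\le C_0\Lambda .
\]
\end{lemma}

\begin{proof}
Part (i) is classical \cite{MB}. For (ii), differentiate under the integral
sign. One finds $\partial_1w_1(0)=\pi^{-1}\int z_1z_2|z|^{-4}f\,dz=S_f(0)$, and
the off-diagonal entries vanish by symmetry. For (iii), apply (i) to the
restriction of $f$ to $B_{2|x|}$ and (ii) to the rest.

For (iv), let $f'(z)=f(z)\chi(20|z-x|/|x|)$ and $w'=K*f'$. Then
$\partial_\nu w'=K*\partial_\nu f'=O(\Lambda)$. The equations
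$\nabla\cdot w'=0$ and ${\rm curl}\,w'=f'$ bound the derivative in the
perpendicular direction. The part of $f-f'$ in $B_{2|x|}$ is at distance at
least $|x|/20$ from $x$, so it contributes $O(\Lambda)$ to $\nabla w(x)$. The
part outside $B_{2|x|}$ is covered by (ii). This bounds the first term. If
$|x_1|\ge|x_2|$, the second term is bounded by (iii), and the third by averaging
$\partial_2w_2$ over the segment from $(x_1,0)$ to $x$. The other case is
symmetric.
\end{proof}

We rescale space by $R$, so that $\omega_0^\sharp$ will be supported in $B_3$.
Time and the values of the vorticity are unchanged. Write $v^\st=K*\omega^\st$,
and similarly for the other parts, and let $v^\flat=v-K*\omega^\sharp$.

Put $V=(200C_0T)^{-1}$ and $\gamma(t)=t/(100T)$. With $J$ to be chosen, define
$\omega^\st_0=\omega_0^+-\omega_0^-$, where
\[
\omega_0^+=V\chi(|x|)\zeta(\lambda x_1)\zeta(\lambda x_2),\qquad
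\omega_0^-=2\omega_0^+\,\chi(e^J|x|)\,\zeta(\lambda(x_1-x_2)).
\]
The negative part cancels the strain of the positive part at time $0$, and is
then swept towards the $x_1$-axis. In this section we assume about the other
two parts only that
\begin{equation}\label{inner}
\omega_0^\os+\omega_0^\mx\text{ is smooth, odd, supported in }B_{\lambda^{-7}},
\text{ and bounded by }C_*(1+\tau^{-1}).
\end{equation}

In the original variables the full velocity vanishes at the origin and is
log-Lipschitz, uniformly in $\lambda$ and $J$. Hence, for $t\le T$, the
transported $\omega^\flat$ stays outside a fixed disc $B_{r_0}$, while
$\omega^\sharp$ stays in $B_{r_0/4}$. On $B_{r_0/2}$ the derivatives of
$v^\flat$ are therefore bounded. On the torus we use here that the periodic
kernel differs from $K$ by a function that is smooth near $0$. After rescaling
we obtain
\begin{equation}\label{ambient}
|\nabla v^\flat|+|\nabla^2v^\flat|\le C,\qquad |v_j^\flat|\le C|x_j|
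\qquad\text{for }|x|\le r_0/(2R).
\end{equation}
By \eqref{ambient} and Lemma~\ref{BS}(i), the radius of the support of
$\omega^\sharp$ grows at most exponentially, so it stays below a constant $C$.
These constants do not depend on $J$.

\begin{lemma}\label{starter}
One can fix $J$, independently of $\lambda$, so that the following holds under
\eqref{inner}. We have $\|\nabla v_0^\st\|_\infty\le C$. For $0\le t\le T$, the
function $\omega^\st$ vanishes on $B_{\lambda^{-2}}$, and
\[
\tfrac12V\gamma(t)\le L^{-1}S_{\omega^\st(t)}(0)\le V .
\]
\end{lemma}

\begin{proof}
The three factors $\zeta$ vary only within distance $2/\lambda$ of the axes and
the diagonals, and each is constant along the corresponding line. For
$|x|\ge100/\lambda$, the disc in Lemma~\ref{BS}(iv) meets at most one of these
strips. For smaller $|x|$ we have $|\nabla\omega_0^\st|\le C\lambda\le C/|x|$.
So Lemma~\ref{BS}(iv) applies with $\Lambda\le C$. On a circle of radius
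$r\le e^{-J}$ we have $\omega_0^\st=V\,{\rm sgn}(x_2-x_1)$ in the first
quadrant, except on angles of total size $O(1/(\lambda r))$. Also
$\omega_0^\st=0$ for $r<1/\lambda$. Thus $|S_{\omega_0^\st}|\le C(1+J)$, which
proves the first claim.

In the rest of the proof, constants are independent of $J$. Note that
$|\omega^\st|\le V$ and $e^{C_0Vt}-1\le\gamma(t)\le1/100$. By
Lemma~\ref{BS}(i) and \eqref{ambient}, the radius $r$ of the support of
$\omega^\os+\omega^\mx$ satisfies $\dot r/r\le C+C_0V|\log r|$. Hence
$r\le\lambda^{-6}$ and $|v^\os+v^\mx|\le C\lambda^{-6}$.

Along a bounded trajectory with $x_1,x_2\ge\lambda^{-3}$ we therefore have
$|\dot x_j/x_j|\le C+C_0V|\log x_j|$. By Gronwall's inequality and a continuity
argument, any trajectory that lies in $[\lambda^{-1},2]^2$ at time $0$ or at
time $t$ satisfies
\[
|\log x_j(t)-\log x_j(0)|\le C+\gamma(t)\min\{|\log x_j(0)|,|\log x_j(t)|\}.
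\]
In the first quadrant, and for large $J$, this has three consequences:
\begin{itemize}
\item $\omega^\pm(t)$ are supported in $\{x_1,x_2\ge c\lambda^{-1-\gamma}\}$;
\item $\omega^+(t)=V$ on $\{C\lambda^{-1+\gamma}\le x_1,x_2\le1/C\}$;
\item $\omega^-(t)$ is supported in $\{|x|\le e^{-J/2}\}$.
\end{itemize}
Since $0\le\omega^+\le V$ and $\omega^-\ge0$, the first of these gives the
vanishing of $\omega^\st$ on $B_{\lambda^{-2}}$ and the upper bound.

Define $\vartheta_*(t)\le\pi/4$ by $\cos2\vartheta_*=3\gamma(t)$. We claim that
the support of $\omega^-(t)$ lies in $\{\vartheta<\vartheta_*(t)\}$. This is
true at $t=0$. Consider a time at which the support lies in
$\{\vartheta\le\vartheta_*\}$. For $0\le r\le e^{-J/2}$ put
$\ell=\min\{\log(1/r),(1+\gamma)L\}$. The second consequence gives
\[
\frac\pi{2V}S_{\omega^+}(r)\ge\min\{\log(1/r),(1-\gamma)L\}-C
\ge(1-2\gamma)\ell-C .
\]
Since $\omega^-\le2V$ and
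$2\int_0^{\vartheta_*}\sin2\vartheta\,d\vartheta=1-3\gamma$, the first and third
give
\[
\frac\pi{2V}S_{\omega^-}(r)\le(1-3\gamma)(\ell-J/2)+C .
\]
Hence, for large $J$,
\begin{equation}\label{positive}
\frac\pi{2V}S_{\omega^\st}(r)\ge\gamma\ell+J/3 .
\end{equation}
Suppose a particle in the support of $\omega^-$ reaches the ray
$\vartheta=\vartheta_*$ at a first time. At that time Lemma~\ref{BS}(iii) and
\eqref{positive} give
\[
\dot\vartheta\le-S_{\omega^\st}(|x|)\sin2\vartheta_*+C\le-cJ+C<\dot\vartheta_*
\]
if $J$ is large, which is impossible. This proves the claim, and
\eqref{positive} at $r=0$ is the lower bound.
\end{proof}

\section{Making the strain oscillate}\label{S4}

Fix a smooth function $A$ on $[0,T]$ with the following properties. It vanishes
on $[0,2\tau/3]$. It equals $51$ at $\tau,2\tau,\dots,N\tau$ and on
$[N\tau,T]$. For $1\le k\le N$, its range on $[(k-1)\tau,k\tau]$ is $[0,51]$ if
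$k$ is odd and $[51,102]$ if $k$ is even. Finally, $G=\max|\dot A|$ is at most
an absolute constant times $1/\tau$. Our aim is a strain at the origin whose
time integral is close to $LA$.

The strain of the starter is known only through the bounds of
Lemma~\ref{starter}. We therefore design an oscillator for each element of
\[
\mathcal K=\big\{\eta\in{\rm Lip}[0,T]:\ \eta(0)=0,\
\tfrac12V\gamma\le\dot\eta\le V\ \text{a.e.}\big\},
\]
and select $\eta$ afterwards by a fixed point argument. The set $\mathcal K$ is
convex and compact in $C[0,T]$, and its elements satisfy $0\le\eta\le1/200$.
Put $g(t)=G\zeta(3t/\tau)$ and
\[
\Sigma(\sigma,t)=\dot\eta(t)+\big(g(t)+\dot A(t)\big)\zeta(\sigma-9)
-g(t)\zeta(\sigma-11),\qquad F=\frac\pi2\,\partial_\sigma\Sigma .
\]
The quantity $L\Sigma(\sigma,t)$ will be the strain at distance
$\lambda^{-\sigma}$ from the origin. The function $F$ is smooth, independent of
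$\eta$, and zero unless $\sigma\in[10,11]\cup[12,13]$ and $t\ge\tau/3$. Since
$g+\dot A\ge0$, we have
\begin{equation}\label{Sigma}
\begin{aligned}
&\Sigma=\dot\eta\ \text{ if }\sigma\le10,
&&\Sigma\ge\dot\eta\ \text{ if }\sigma\le12\text{ or }t\le2\tau/3,\\
&\Sigma=\dot\eta+\dot A\ \text{ if }\sigma\ge13,\qquad
&&\Sigma\ge\dot A\ \text{ if }\sigma\ge11 .
\end{aligned}
\end{equation}

In the first quadrant we use the logarithmic coordinates
\[
\sigma_j=-\frac{\log x_j}L,\qquad
z(x)=(q,b)=\Big(\frac{\sigma_1+\sigma_2}2,\frac{\sigma_2-\sigma_1}2\Big).
\]
Thus $\min_j\sigma_j=q-|b|$, and the diagonal is $\{b=0\}$. Let $\Psi_t$ be the
flow of the model system
\begin{equation}\label{model}
\dot q=0,\qquad \dot b=\Sigma(q-|b|,t).
\end{equation}
The maps $\Psi_t$ are bi-Lipschitz, uniformly in $t\le T$ and
$\eta\in\mathcal K$. We want a transported function that equals $F$ on the
diagonal. This is not automatic, because a particle may cross the diagonal
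several times.

\begin{lemma}\label{tape}
For each $\eta\in\mathcal K$ there is a function $W_0$, supported in
$\{q-|b|\ge8,\ q\le14\}$ and bounded by $\max|F|$, such that
$W(\cdot,t)=W_0\circ\Psi_t^{-1}$ satisfies
\[
W(q,0,t)=F(q,t)\qquad\text{for all }q\text{ and }0\le t\le T .
\]
The functions $W_0$ are uniformly Lipschitz and depend continuously on $\eta$
in the uniform norm.
\end{lemma}

\begin{proof}
Write $\Psi_t^{-1}(q,0)=(q,\beta(q,t))$. We first show that
\begin{equation}\label{consistent}
|F(q,t)-F(q,t')|\le C|\beta(q,t)-\beta(q,t')| .
\end{equation}
Let $t<t'$, and let $b(\cdot)$ solve \eqref{model} with $b(t)=0$. As
$\Psi_{t'}$ is Lipschitz, it suffices to bound the left-hand side by $Cb(t')$
when $q\in[10,11]\cup[12,13]$. Since $\dot\eta\ge c$ on $[\tau/3,T]$, we always
have $|F(q,t)-F(q,t')|\le C(\eta(t')-\eta(t))$.

If $q\in[10,11]$, then $\dot b\ge\dot\eta$ by \eqref{Sigma}, and we are done.

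If $q\in[12,13]$, then $F(q,\cdot)$ is constant after time $2\tau/3$, so we may
assume $t<2\tau/3$. Put $t''=\min(t',2\tau/3)$ and $d=\eta(t'')-\eta(t)<1$. The
left-hand side of \eqref{consistent} is at most $Cd$, and $b(t'')\ge d$ by
\eqref{Sigma}. After time $2\tau/3$, as long as $|b|\le q-11$, we have
$\dot b\ge\dot A$, and hence $b\ge d+A\ge d$. Once $b\ge q-11\ge1$, it stays so,
because $\dot b\ge0$ wherever $|b|\ge q-12$. Thus $b(t')\ge d$, and
\eqref{consistent} follows.

Both $F$ and $\beta$ are Lipschitz in $q$. So \eqref{consistent} shows that
$(q,\beta(q,t))\mapsto F(q,t)$ is a well-defined Lipschitz function, with a
constant $C_1$ independent of $\eta$. Extend it by
\[
z\mapsto\inf_{q,t}\big\{F(q,t)+C_1|z-(q,\beta(q,t))|\big\},
\]
and truncate the extension at $\pm\max|F|$. Where $F(q,t)\neq0$ we have
$10\le q\le13$ and $q-|\beta(q,t)|\ge9$, by the first identity in
\eqref{Sigma}. Multiplying by a fixed cutoff therefore achieves the support
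condition without changing the prescribed values. Finally, $\Sigma-\dot\eta$
does not depend on $\eta$. The integral form of \eqref{model} and Gronwall's
inequality then show that $\beta$, and hence $W_0$, is continuous in $\eta$.
\end{proof}

By \eqref{Sigma}, $W(\cdot,t)$ is supported in
$\{7.9\le\sigma_1,\sigma_2\le20.1\}$. Let $\widetilde W_0$ be the mollification
of $W_0$ at scale $1/L$, and define
\[
\omega_0^\os(x)=\widetilde W_0(z(x)).
\]
This function is supported in $B_{\lambda^{-7}}$, and
$|\nabla^j\omega^\os_0|\le C_j\lambda^{21j}$.

Let $Z$ be $\widetilde W_0$ or $W(\cdot,t)$, and let $f=Z(z(x))$. Then
$|x_i\partial_if|\le C/L$, so Lemma~\ref{BS}(iv) applies with $\Lambda\le C$.
The point with polar coordinates $(\lambda^{-q},\vartheta)$ has
$z=(q,0)+O((1+|\log\sin2\vartheta|)/L)$. Hence
\begin{equation}\label{Sf}
S_f(\lambda^{-\sigma})=\frac{2L}\pi\int_{-\infty}^\sigma Z(q,0)\,dq+O(1).
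\end{equation}
Since $W_0(q,0)=F(q,0)=0$, we have $\widetilde W_0(q,0)=O(1/L)$. It follows that
$\|\nabla v_0^\os\|_\infty\le C$.

The mixer $\omega_0^\mx$, defined in the next section, will be independent of
$\eta$, supported in $B_{\lambda^{-22}}$, and bounded by $1/\lambda$. So
\eqref{inner} holds for every $\eta\in\mathcal K$. Solve the Euler equations
with the resulting data, and consider the map
\[
\eta\longmapsto\Big(t\mapsto L^{-1}\int_0^tS_{\omega^\st(t')}(0)\,dt'\Big).
\]
It sends $\mathcal K$ into itself, by Lemma~\ref{starter}. It is continuous,
because for fixed $\lambda$ the data depend continuously on $\eta$ in every
$C^k$, and $\omega^\st$ stays away from the origin. By Schauder's theorem it has
a fixed point, which we use from now on.

\begin{lemma}\label{oscillator}
Let $v^\out=v-v^\mx$ and
$a(t)=-51L+\int_0^t\partial_1v_1^\out(0,t')\,dt'$. On $[0,T]$,
\[
|a-L(A-51)|\le L/10,\qquad |\dot a|\le CL,\qquad
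|\nabla^2v^\out|\le C\lambda^{21}\ \text{ on }B_{\lambda^{-22}} .
\]
\end{lemma}

\begin{proof}
Put $\bar\omega(x,t)=W(z(x),t)$ and
$\delta(t)=\|\omega^\os(t)-\bar\omega(t)\|_\infty$, so that $\delta(0)\le C/L$.
Let $\mathcal R=\{7\le\sigma_1,\sigma_2\le21\}$. We list the contributions to
$v_1/x_1$ and to $-v_2/x_2$ in $\mathcal R$.
\begin{itemize}
\item $v^\flat$ and $v^\mx$ give $O(1)$, by \eqref{ambient} and
Lemma~\ref{BS}(i).
\item $v^\st$ gives $L\dot\eta+O(1)$, by Lemma~\ref{BS}(ii) and the choice of
$\eta$.
\item $K*\bar\omega$ gives $L\Sigma(q-|b|,t)-L\dot\eta+O(1)$, by
Lemma~\ref{BS}(iv), \eqref{Sf} and Lemma~\ref{tape}.
\item $K*(\omega^\os-\bar\omega)$ gives $O(L\delta)$, by Lemma~\ref{BS}(i).
\end{itemize}
Thus, while a fluid particle $x(t)$ is in $\mathcal R$, its coordinates
$z(x(t))$ solve \eqref{model} up to an error $O(\delta+1/L)$. The point
$\Psi_t^{-1}z(x(t))$ then moves with speed $O(\delta+1/L)$.

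Along any trajectory $\omega^\os$ is constant, while
$\bar\omega=W_0(\Psi_t^{-1}z(x(t)))$ vanishes outside $\mathcal R$. Therefore
$\delta(t)\le C/L+C\int_0^t\delta$, and so $\delta\le C/L$. The same speed bound
shows that the particles carrying $\omega^\os$ stay within $C/L$ of the support
of $W$ in the coordinates $z$. In particular they stay in $\mathcal R$, and
$\omega^\os=0$ on $B_{\lambda^{-21}}$.

Lemma~\ref{BS}(ii) now gives the bound on $\nabla^2v^\out$. With \eqref{Sf} and
\eqref{Sigma} it also gives
\[
\dot a=L\dot\eta+S_{\bar\omega}(0)+O(1)=L(\dot\eta+\dot A)+O(1).
\]
Since $0\le\eta\le1/200$, the remaining claims follow.
\end{proof}

\section{Alternating shear flows}\label{S5}

We remove the linear part of $v^\out$ by the change of variables
\begin{equation}\label{y}
x=\lambda^{-500}\big(e^{a(t)}y_1,\ e^{-a(t)}y_2\big).
\end{equation}
Here $|a|\le51.1L$, and $a(0)=-51L$ does not depend on $\eta$. Put
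\[
M=\lambda^{10},\qquad Y=\lambda^{50},\qquad H=\lambda^{100},\qquad
Q=\{|y_1-Y|\le M,\ |y_2-Y|\le M\}.
\]
Let $\varphi(r)=\chi\big(||r|-Y|/M\big)\sin r$. Let $\phi\not\equiv0$ be a fixed
smooth odd function on $\R$, supported in $\{1\le|r|\le2\}$, with
$0\le\phi\le1$ on $[1,2]$. We take $\omega^\mx=f_1+f_2+f_3$, where at time $0$
\begin{gather*}
f_1=\lambda^{-49}\varphi(y_1)\phi(y_2/H),\qquad
f_2=\lambda^{-49}\phi(y_1/H)\varphi(y_2),\\
f_3=\lambda^{-400}y_1\,\chi(|y_1-Y|/M)\,\chi(|y_2-Y|/M).
\end{gather*}
The strips $f_1$ and $f_2$ will shear the square $Q$. The weak part $f_3$ is
needed only to obtain \eqref{lower} for the vorticity.

The mixer has the properties promised in Section~\ref{S4}, and
$|\nabla^j\omega_0^\mx|\le C_j\lambda^{551j}$. By Lemma~\ref{BS}(i),
$\|\nabla v_0^\mx\|_\infty\le1$. Together with the bounds already obtained for
the other two parts, this proves Proposition~\ref{step}(a). It remains to prove
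(b). Put
\[
m(r)=r\int_1^2e^{-rr'}\phi(r')\,dr',\qquad
\epsilon_1=He^{-2a},\qquad \epsilon_2=He^{2a}.
\]
Note that $0<m(r)\le re^{-r}$, $|rm'(r)|\le C$, and $\epsilon_i\ge\lambda^{-3}$.

\begin{lemma}\label{shears}
For $0\le t\le T$, fluid particles in $Q$ move according to
\[
\dot y_1=\lambda\,m(\epsilon_2)\cos y_2+E_1,\qquad
\dot y_2=-\lambda\,m(\epsilon_1)\cos y_1+E_2,
\]
where $\|E(\cdot,t)\|_{C^1(Q)}\le C\lambda^{-9}$.
\end{lemma}

\begin{proof}
The initial vorticity is bounded and its gradient is at most $\lambda^C$. The
classical estimate
$\frac d{dt}\log\|\nabla\omega\|_\infty\le C\|\nabla v\|_\infty
\le C\log(e+\|\nabla\omega\|_\infty)$
then gives $\|\nabla v\|_\infty\le CL$ on $[0,T]$. Hence
$\|\nabla f_3(t)\|_\infty\le\lambda^C$, and
$\|\nabla K*f_3\|_\infty\le CL\lambda^{-350}$ by Lemma~\ref{BS}(i).

The disc $|y|\le10H$ lies in $|x|\le\lambda^{-348}$. There the field
$v^\out-\dot a\,\DD x+K*f_3$ has gradient $O(\lambda^{-327})$, by
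Lemma~\ref{oscillator}, and it vanishes at the origin. Passing to the variables
$y$ multiplies gradients by at most $\lambda^{104}$. Thus, on this disc,
\[
\dot y=\nabla_y^\perp(\psi_1+\psi_2)+O_{C^1}(\lambda^{-100}),\qquad
(e^{-2a}\partial_{y_1}^2+e^{2a}\partial_{y_2}^2)\psi_i=f_i ,
\]
where $\psi_i$ is the decaying solution. The roles of $f_1$ and $f_2$ are
exchanged by $y_1\leftrightarrow y_2$, $a\to-a$, so we state the estimates for
$f_1$.

\emph{The strips hardly move.} Let
$Q_1=\{|y_1-Y|\le3M,\ H/2\le y_2\le3H\}$, and let $Q_2$ be its reflection in the
diagonal. Suppose that, in the first quadrant, each $f_i$ is supported in $Q_i$.
A vorticity bounded by $1$ on a rectangle with sides $l_1,l_2$ induces a speed
at most $C\min(l_1,l_2)\log(e+l_1/l_2+l_2/l_1)$. So $f_1$ contributes at most
$CL\lambda^{-49}M$ to $|\dot y_1|$, and at most $CL\lambda^{-49}H$ to
$|\dot y_2|$.

In the variables $x$, the support of $f_2$ has area at most
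$C\lambda^{-1000}MH$, and its distance from $Q_1$ is at least
$c\lambda^{-500}He^{|a|}$. So $f_2$ contributes at most $C\lambda^{-49}M$ to
$|\dot y|$ in $Q_1$. Altogether
\[
|\dot y_1|+|\dot y_2|/H\le CL\lambda^{-39}\qquad\text{in }Q_1 .
\]
By a continuity argument the assumption on the supports holds up to time $T$.
Moreover, as functions of $y$,
\begin{equation}\label{frozen}
|f_1(t)-f_1(0)|\le CL\lambda^{-88}.
\end{equation}

\emph{The field of a strip.} Take the Fourier transform in $y_1$, with dual
variable $\xi$, and put $r=\epsilon_1|\xi|$. Since $f_1$ is odd in $y_2$, for
$|y_2|<H/2$ we have
\[
\widehat\psi_1(\xi,y_2)=-\frac{\sinh(ry_2/H)}{|\xi|}
\int_{H/2}^{3H}e^{-ry'/H}\widehat f_1(\xi,y')\,dy' .
\]
For $|y_2-Y|\le M$, the function $\sinh(ry_2/H)$ and its first two derivatives
in $y_2$ are $O(re^{r/4}Y/H)$. By \eqref{frozen}, the transform of
$f_1(t)-f_1(0)$ is $O(LM\lambda^{-88})$. This difference therefore contributes
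to the $C^2(Q)$ norm of $\psi_1$ at most
\[
CLMY\lambda^{-88}\int(1+\xi^2)\,\epsilon_1e^{-\epsilon_1|\xi|/4}\,d\xi
\le CL\lambda^{-28}(1+\epsilon_1^{-2})\le CL\lambda^{-22}.
\]

The contribution of $f_1(0)$ to $\widehat\psi_1$ is
\begin{equation}\label{mainpart}
-\lambda^{-49}\,\widehat\varphi(\xi)\,\frac{m(r)}{|\xi|}\,
\frac{H\sinh(ry_2/H)}r .
\end{equation}
For $|y_2-Y|\le M$ the last factor equals $Y+O(Me^{r/2})$, and the error bound
also holds for two derivatives in $y_2$. We have
$|\widehat\varphi(\xi)|\le CM(1+M||\xi|-1|)^{-10}$, and consequently
\begin{gather*}
\int(1+\xi^2)|\widehat\varphi|\,\frac{m(r)e^{r/2}}{|\xi|}\,d\xi\le C,\\
\int(1+\xi^2)|\widehat\varphi|\,\Big|\frac{m(r)}{|\xi|}-m(\epsilon_1)\Big|\,d\xi
\le\frac CM .
\end{gather*}
Indeed, on $|\xi|\le1/2$ we use $|\widehat\varphi|\le CM^{-9}$ and
$\int m(r)e^{r/2}|\xi|^{-1}d\xi\le C$. On $|\xi|\ge1/2$ the multiplier
$m(r)/|\xi|$ is bounded and Lipschitz, uniformly in $\epsilon_1$, and it equals
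$m(\epsilon_1)$ at $|\xi|=1$.

So \eqref{mainpart} is the transform of
$-\lambda^{-49}Ym(\epsilon_1)\varphi(y_1)$, up to an error whose $C^2(Q)$ norm
is at most $C\lambda^{-49}(M+Y/M)$. That is,
\[
\psi_1=-\lambda\,m(\epsilon_1)\sin y_1+O_{C^2(Q)}(\lambda^{-9}).
\]
The corresponding formula for $\psi_2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}(b)]
Fix $t\in[N\tau,T]$. Put $t_k=k\tau$ for $0\le k<N$, and $t_N=t$. Let
$I_k=[t_{k-1},t_k]$.

Let $k$ be odd. By Lemma~\ref{oscillator}, $\epsilon_1\ge\lambda^{99}$ on $I_k$,
so the term containing $m(\epsilon_1)$ can be absorbed in $E_2$. On the same
interval $\epsilon_2$ takes values below $\lambda^{-1}$ and above
$\lambda^{99}$, and $|\dot\epsilon_2/\epsilon_2|\le CL$. It therefore spends a
time at least $c/L$ in $[1,2]$. The strength of the shear on $I_k$ thus
satisfies
\[
c\lambda/L\le\kappa_k:=\lambda\int_{I_k}m(\epsilon_2)\,dt'\le C\lambda .
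\]
For even $k$ the same holds with the indices $1$ and $2$ exchanged.

Let $Q'$ be the square concentric with $Q$ and of half its side. Speeds in $Q$
are $O(\lambda)$, so a particle that is within distance $1$ of $Q'$ at time $t$
stays in $Q$ throughout $[0,T]$. Call a point of $Q'$ \emph{good} if the
trajectory $y(\cdot)$ through it at time $t$ satisfies
\[
|\sin y_j(t_k)|\ge1/L\qquad\text{for }j=1,2\text{ and }1\le k\le N .
\]
The flow preserves area in the variables $y$. Each of these $2N$ conditions
therefore excludes an area at most $CM^2/L$, and the good points have area at
least $M^2/2$.

Let $y(\cdot)$ be the trajectory of a good point, and let $y(\cdot)+d(\cdot)$ be
the trajectory with $d(t)=(0,\lambda^{-N-1})$. We follow $d$ backwards in time.
Put $D_k=|d(t_k)|$. For odd $k$, Lemma~\ref{shears} gives on $I_k$
\begin{gather*}
\dot y_2=O(\lambda^{-9}),\qquad \dot d_2=O(\lambda^{-9}|d|),\\
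\dot d_1=-\lambda\,m(\epsilon_2)\big(d_2\sin y_2+O(d_2^2)\big)
+O(\lambda^{-9}|d|).
\end{gather*}
We also have $|\dot d_1|\le C\lambda|d_2|+C\lambda^{-9}|d|$. It follows that
$|d|\le C\lambda D_k$ and $d_2=d_2(t_k)+O(\lambda^{-8}D_k)$ on $I_k$. The first
of these bounds also holds for even $k$, so $D_k\le C\lambda^{-k-1}$. In
particular $\lambda D_k^2\le D_k$ for $k\ge1$. Integrating over $I_k$, we obtain
for odd $k$
\[
d_1(t_{k-1})=\kappa_k\,d_2(t_k)\sin y_2(t_k)+O(D_k),\qquad
d_2(t_{k-1})=O(D_k).
\]
Consequently, if $|d_2(t_k)|\ge|d_1(t_k)|$, then
\[
|d_1(t_{k-1})|\ge c\lambda L^{-2}|d_2(t_k)|\ge|d_2(t_{k-1})| .
\]
For even $k$ the same implication holds with the indices exchanged. Since $N$
is odd, downward induction from $k=N$ gives
\[
|d_1(0)|\ge(c\lambda L^{-2})^N\lambda^{-N-1}\ge\lambda^{-2}.
\]

We now undo \eqref{y} and the rescaling by $R=\lambda^{-P}$. The displacement
$d(t)$ becomes a vector $h$, the same for all good points, with
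$0<|h|\le\lambda^{-N}$. The good points form a subset of $B_R$ of area at least
$\lambda^{-2P-1000}$. At time $0$ the first coordinates of the two particles
differ by at least $\lambda^{-P-553}$, and hence so do their values of
$\sin2\pi x_1$. On $Q$ the initial vorticity is $\lambda^{-400}y_1$, so their
vorticities differ by at least $\lambda^{-402}$. Both quantities are
transported, and \eqref{lower} follows.
\end{proof}

\section{Conservation of energy for the rough solution}\label{S6}

Energy is conserved by weak solutions in $L^3_tB^s_{3,\infty}$ with $s>1/3$
\cite{CET}. The shear flows of \cite{BT} show that no converse holds, by
starting from rough data. The solution of Theorem~\ref{main} starts far above
the Onsager exponent $1/3$, lies in no $B^s_{3,\infty}$ with $s>0$ for $t\neq0$,
and still conserves energy.

This solution also satisfies the local energy equality. Indeed, the smooth
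solutions $U^n$ are uniformly bounded, since $\omega^n$ is bounded in $L^4$ and
$u_3^n$ is transported. Hence $U^n\to u$ in $L^3$ and the pressures converge in
$L^{3/2}$, locally uniformly in time. The local equality passes to the limit.

It is also the vanishing viscosity limit, as is known for shear flows
\cite{BTW}. Let $u^\nu$ be any Leray--Hopf solution with viscosity $\nu$ and
data $u_0$. The relative energy inequality gives, for $0\le t\le n$,
\[
\|u^\nu(t)-U^n(t)\|_2^2\le
G_n^2\Big(\|u_0-U^n(0)\|_2^2+\nu\int_0^n\|\nabla U^n\|_2^2\,dt'\Big).
\]
Letting $\nu\to0$ and then $n\to\infty$, we find that $u^\nu\to u$ in $L^2$,
locally uniformly in $t\ge0$.

\section{Conclusion}

\begin{enumerate}
\item The exponent $\alpha^2$ of \cite{BT} is particular to shear flows. Data in
every $C^{0,\alpha}$, $\alpha<1$, can lose all H\"older and Sobolev regularity
at once. Neither the energy inequality nor the vanishing viscosity limit offers
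a more regular solution.

\item Among flows independent of one coordinate, the threshold for this total
loss is exactly the Lipschitz class. In the plane, the vorticity can lose all
fractional regularity from every supercritical Sobolev space. If the vorticity
is bounded, the optimal decay of its Sobolev exponent on $\T^2$ is $1/t$.

\item Our proof uses the exact passivity of $u_3$ and the odd symmetry, and it
locates the loss only near the line $x_1=x_2=0$. We do not know whether total
loss occurs for Lipschitz or $C^1$ data that depend on all three variables, for
finite-energy data on $\R^3$, or for data in $H^\sigma(\T^3)$ with
$2\le\sigma<5/2$.
\end{enumerate}

\end{document}
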